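\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz-cd}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=0pt}

\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\Top}{\mathsf{Topos}}
\newcommand{\Loc}{\mathsf{Loc}}
\newcommand{\sLoc}{\mathsf{sLoc}}
\newcommand{\Spc}{\mathsf{Spc}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Psh}{Psh}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\el}{el}
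\DeclareMathOperator*{\colim}{colim}

\title{Localic $\infty$-groupoids and the Joyal--Tierney theorem for $\infty$-toposes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $\infty$-topos is the $\infty$-category of equivariant sheaves on an $\infty$-groupoid object in locales. This extends the representation theorem of Joyal and Tierney to higher topos theory, with no hypothesis of truncation or hypercompleteness. The $\infty$-groupoid can be chosen so that its horn maps are open surjections. It can also be chosen to be fibrant in the effective model structure of Gambino, Henry, Sattler and Szumi\l{}o. The main step is to embed an arbitrary $\infty$-topos in the sheaves on a locale, as a full subcategory closed under limits and colimits. We obtain this locale from a small object argument in which lifting problems are solved by a change of base.
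\end{abstract}

\section*{Introduction}

\noindent\textbf{Context and motivation.}
A theorem of Joyal and Tierney~\cite{JT} states that every Grothendieck topos is the category of equivariant sheaves on an open localic groupoid. Its proof has two parts. One first covers the topos by a locale, as in~\cite{Dia}, and then shows that sheaves descend along the cover. Joyal and Moerdijk~\cite{JM} later found covers that are connected and locally connected and that preserve cohomology.

The purpose of this paper is to decide whether the theorem holds for the $\infty$-toposes of~\cite{HTT}, with $\infty$-groupoids in place of groupoids. As far as we know, this question has remained open, and the obstacle lies already in the first part of the classical proof. The left exact localisation that defines an $\infty$-topos may invert $\infty$-connected maps. Doing so leaves no trace on truncated objects, and in particular none on the subterminal objects from which a locale is made.

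The closest result known to us is Lurie's version of Barr's theorem~\cite[\S A.4]{SAG}, which covers any $\infty$-topos by a Boolean locale. Sheaves on a Boolean locale are hypercomplete, so this cover is conservative only if the $\infty$-topos is hypercomplete. In the $\infty$-topos of parametrised spectra~\cite{Hoy}, for example, it sends every spectrum to the terminal object.

We show that the answer is positive for all $\infty$-toposes. We use the work of Gambino, Henry, Sattler and Szumi\l{}o~\cite{GHSS} on $\infty$-groupoid objects in lextensive categories. It applies to locales, although these do not form a locally presentable category, and it supplies a homotopy theory of localic $\infty$-groupoids.

\smallskip
\noindent\textbf{Main results.}
For a locale $Y$, let $\Sh(Y)$ be the $\infty$-topos of sheaves of spaces on $Y$, without hypercompletion. For a simplicial locale $Y_\bullet$, the $\infty$-topos of \emph{equivariant sheaves} is
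\begin{equation}\tag{$\ast$}\label{eq:equivariant}
\Sh(Y_\bullet)=\lim_{[n]\in\Delta}\Sh(Y_n),
\end{equation}
where the limit is taken along inverse image functors. The \emph{horn maps} of $Y_\bullet$ are the restrictions $Y_n\to Y(\Lambda^k[n])$ to the locales of horns, for $n>0$ and $0\le k\le n$. For an arbitrary $\infty$-topos $\cat X$, we prove:
\begin{itemize}[itemsep=0pt]
\item Theorem~\ref{thm:cover}: there are a locale $Y$ and a geometric morphism $\Sh(Y)\to\cat X$ whose inverse image is fully faithful and preserves all small limits, also after any base change;
\item Theorem~\ref{thm:open}: $\cat X\simeq\Sh(Y_\bullet)$ for a simplicial locale whose face maps and horn maps are open surjections;
\item Theorem~\ref{thm:effective}: $\cat X\simeq\Sh(Y_\bullet)$ for a simplicial locale whose horn maps are split epimorphisms, that is, for a Kan complex in locales in the sense of~\cite{GHSS}.
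\end{itemize}
We also find that every subtopos of a localic $\infty$-topos, such as its hypercompletion, is presented by an ordinary open equivalence relation on a locale (Corollary~\ref{cor:relation}).

\smallskip
\noindent\textbf{Novel aspects.}
In the enriched small object argument of~\cite[Theorem~3.14]{GHSS}, lifting problems are solved uniformly, by a section of a single map. The section is reached in $\omega$ steps of a very restricted kind, and the argument relies on the exactness properties of these steps instead of on presentability.

Our construction resembles this method, but acts on the base over which objects live. To make a sheaf $A$ terminal, one has to fill all spheres in it. Instead of attaching cells to $A$, we pass to a locale over which the sheaf of fillers has a tautological section. The relative homotopy type of this locale is the sheaf of fillers itself. The step therefore loses no information over an $\infty$-topos in which $A$ was terminal already, and this remains true in the limit of $\omega$ steps. In this way we impose an arbitrary left exact localisation by maps of locales (Proposition~\ref{prop:soa}).

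Several other ingredients adapt known ideas. Inverse limits of connected and locally connected morphisms were studied by Moerdijk~\cite{Moe}. The labelling of simplices in Section~\ref{sec:posets} goes back to Segal~\cite{Seg}; see also~\cite[\S6.3.7]{Ker}. The construction of Section~\ref{sec:section} is a partial product in the sense of Pasynkov~\cite{Pas}. Hypercovers are used as in~\cite{Del}, and degeneracies are restored by the right adjoint considered in~\cite[Section~12]{GHSS}. Finally, we quote a base change theorem of Martini and Wolf~\cite{MW}, stated as Theorem~\ref{thm:MW}.

\smallskip
\noindent\textbf{Outline of the paper.}
There are three parts. The first, Sections~\ref{sec:locales} and~\ref{sec:acyclic}, recalls some higher topos theory and introduces the class of covers that we use. The second, Sections~\ref{sec:posets} to~\ref{sec:soa}, constructs the localic cover. The third, Sections~\ref{sec:descent} and~\ref{sec:effective}, proves descent and derives the two representation theorems.

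\smallskip
\noindent\textbf{Remark.}
We use classical logic, the axiom of choice and the size conventions of~\cite{HTT}.

\section{Locales and $\infty$-toposes}\label{sec:locales}

This section fixes notation and collects the standard facts on which we rely. We write $\Top$ for the $\infty$-category of $\infty$-toposes and geometric morphisms, $\Loc$ for the category of locales, $\Spc$ for the $\infty$-category of spaces, and $\Psh(C)=\Fun(C^\op,\Spc)$. A geometric morphism \emph{inverts} a map if its inverse image does. The opens of a locale $Y$ are identified with the subterminal objects of $\Sh(Y)$.

\begin{enumerate}[label=(T\arabic*),ref=(T\arabic*)]
\item\label{T:limits} $\Top$ has small limits and colimits. A colimit is the limit of the underlying $\infty$-categories along inverse images, and a cofiltered limit is their limit along direct images~\cite[\S\S6.3.2--6.3.4]{HTT}.
\item\label{T:localic} Geometric morphisms $\cat X\to\Sh(Y)$ correspond to frame homomorphisms from the opens of $Y$ to the subterminal objects of $\cat X$. Hence $\Sh\colon\Loc\to\Top$ is fully faithful and preserves limits. We call its essential image the \emph{localic} $\infty$-toposes. If $R$ is a small poset with finite meets, then $\Psh(R)$ is localic~\cite[\S6.4.5]{HTT}.
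\item\label{T:sub} A \emph{subtopos} is an accessible left exact localisation. For a small set $\Sigma$ of maps in $\cat Y$, there is a subtopos $\cat Y[\Sigma^{-1}]$ through which a geometric morphism into $\cat Y$ factors if and only if it inverts $\Sigma$. Every subtopos has this form~\cite[\S6.2.1]{HTT}. Its inclusion is a monomorphism in $\Top$, and its base change along $q\colon\cat Y'\to\cat Y$ is $\cat Y'[(q^*\Sigma)^{-1}]$.
\item\label{T:open} A subterminal object $V\in\cat Y$ determines the open subtopos $\cat Y_{/V}$, obtained by inverting $V\to1$, and its closed complement, obtained by inverting $\varnothing\to V$. The two restriction functors are jointly conservative. Direct images commute with restriction to open subtoposes~\cite[\S\S6.3.5, 7.3.2]{HTT}, \cite[\S A.8]{HA}.
\item\label{T:product} For a small category $D$, the $\infty$-topos $\Fun(D,\cat Y)$ is the product of $\cat Y$ and $\Fun(D,\Spc)$ in $\Top$~\cite[Example~4.8.1.19]{HA}.
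\end{enumerate}

Presheaves of spaces on an arbitrary poset need not form a localic $\infty$-topos~\cite[Appendix~A]{Aok}. The next lemma records what we use instead.

\begin{lemma}\label{lem:localic}\leavevmode
\begin{enumerate}
\item If $\cat Y$ is localic and $\Sigma$ consists of maps between subterminal objects, then $\cat Y[\Sigma^{-1}]$ is localic.
\item If $Q$ is a small poset, then $\Psh(Q)$ is a subtopos of a localic $\infty$-topos.
\item Let $P$ be a small poset with a least element, in which any two elements with a common upper bound have a join. If $\cat Y$ is localic, then so is $\Fun(P,\cat Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), by \ref{T:localic} and \ref{T:sub}, the subtopos has the universal property of sheaves on the quotient frame. For (ii), embed $Q$ in its poset $R$ of lower sets. Restriction $\Psh(R)\to\Psh(Q)$ is left exact and has a fully faithful right adjoint.

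For (iii), let $R$ be $P^\op$ with a new least element $0$. Then $R$ has finite meets, and $\Fun(P,\Spc)$ is the closed complement in $\Psh(R)$ of the subterminal object represented by $0$. It is localic by (i), and we conclude by \ref{T:product} and \ref{T:localic}.
\end{proof}

\section{Acyclic geometric morphisms}\label{sec:acyclic}

We now introduce our class of covers and establish its closure properties. A pullback square
\begin{equation}\label{eq:square}
\begin{tikzcd}
\cat Z' \ar[r,"q'"] \ar[d,"p'"'] & \cat Z \ar[d,"p"]\\
\cat Y' \ar[r,"q"'] & \cat Y
\end{tikzcd}
\end{equation}
in $\Top$ has a \emph{Beck--Chevalley map} $\beta\colon p^*q_*\to q'_*p'^*$. The composite
\[
q_*\longrightarrow p_*p^*q_*\xrightarrow{\;p_*\beta\;}p_*q'_*p'^*\simeq q_*p'_*p'^*
\]
is $q_*$ applied to the unit of $p'^*\dashv p'_*$. Hence
\begin{equation}\label{eq:push}
\text{if $p^*$ and $p'^*$ are fully faithful, then $p_*\beta$ is invertible.}
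\end{equation}

\begin{definition}\label{def:acyclic}
A geometric morphism is \emph{acyclic} if each of its base changes $p\colon\cat Z\to\cat Y$ has the following properties:
\begin{enumerate}
\item $p^*$ is fully faithful;
\item the Beck--Chevalley map of~\eqref{eq:square} is invertible for every $q$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:closure}\leavevmode
\begin{enumerate}
\item Acyclic morphisms are closed under base change and composition.
\item Let $(\cat Z_j)$ be an inverse system, indexed by a small directed poset $J$ with least element $0$, whose transition morphisms are acyclic. Then $\lim_j\cat Z_j\to\cat Z_0$ is acyclic.
\item The fibre product over $\cat Y$ of a small family of acyclic morphisms into $\cat Y$ is acyclic over $\cat Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because Beck--Chevalley maps are compatible with pasting of squares.

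For (ii), let $\cat Z$ be the limit, with projections $r_j\colon\cat Z\to\cat Z_j$. The hypothesis is stable under base change, so it suffices to check the two conditions of Definition~\ref{def:acyclic} for $r_0$ itself. The inverse images classify a cocartesian fibration over $J$, which is also a cartesian fibration. By \ref{T:limits}, $\cat Z$ is its $\infty$-category of cartesian sections, and $r_{j*}$ is evaluation at $j$.

Given $F\in\cat Z_0$, let $G$ be the cocartesian section with $G_0=F$. Since $0$ is initial in $J$, we have $\Map(G,H)\simeq\Map(F,H_0)$ for every section $H$. Since the inverse images of the transition morphisms are fully faithful, every cocartesian edge is cartesian, so $G\in\cat Z$. Thus $G=r_0^*F$, and the unit $F\to r_{0*}r_0^*F$ is invertible. The same argument, applied to the indices above $j$, shows that $r_j^*$ is fully faithful for all $j$, also after base change.

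Let $\beta$ be a Beck--Chevalley map of $r_0$. For each $j$, it is pasted from a Beck--Chevalley map of $\cat Z_j\to\cat Z_0$, which is invertible, and one of $r_j$, which is inverted by $r_{j*}$ according to~\eqref{eq:push}. So $r_{j*}\beta$ is invertible. As the functors $r_{j*}$ are jointly conservative, $\beta$ is invertible.

Part (iii) follows from (i) and (ii), by writing the fibre product as the limit of those of the finite subfamilies.
\end{proof}

\begin{lemma}\label{lem:open}
The inverse image of an acyclic morphism preserves small limits. An acyclic morphism between localic $\infty$-toposes is an open surjection of locales.
\end{lemma}

\begin{proof}
Let $p\colon\cat Z\to\cat Y$ be acyclic. Taking for $q$ the codiagonal $\coprod_I\cat Y\to\cat Y$ shows that $p^*$ preserves $I$-indexed products, and hence all small limits. Taking for $q$ the inclusion of $\cat Y_{/V}$ shows that $p^*$ preserves the implication $V\Rightarrow W$ of subterminal objects. On opens, $p^*$ is therefore injective and preserves all meets and implications. This characterises open surjections~\cite[Chapter~V]{JT}.
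\end{proof}

A geometric morphism $p\colon\cat Z\to\cat Y$ is \emph{locally contractible} if $p^*$ has a left adjoint $p_!$ such that the canonical map
\begin{equation}\label{eq:projection}
p_!(Z\times_{p^*A}p^*B)\longrightarrow p_!Z\times_AB
\end{equation}
is invertible for all $Z\to p^*A$ and $B\to A$. The following is the identification of locally contractible morphisms with smooth ones in~\cite{MW}, in the form that we need.

\begin{theorem}[Martini--Wolf]\label{thm:MW}
If $p$ is locally contractible, then in every pullback square~\eqref{eq:square} the morphism $p'$ is locally contractible and the Beck--Chevalley map is invertible.
\end{theorem}

\begin{corollary}\label{cor:MW}
A locally contractible morphism $p$ with $p^*$ fully faithful is acyclic.
\end{corollary}

\begin{proof}
It remains to show that each $p'^*$ is fully faithful. Passing to left adjoints in $\beta$ gives $p'_!q'^*\simeq q^*p_!$, so $p'_!1\simeq q^*p_!p^*1\simeq1$. By~\eqref{eq:projection}, the counit $p'_!p'^*F\simeq p'_!1\times F\to F$ is invertible.
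\end{proof}

\section{Presheaves on posets}\label{sec:posets}

The goal of this section is to cover a presheaf $\infty$-topos by the presheaves on a poset (Proposition~\ref{prop:poset}). We identify categories with their nerves.

Call a map $A\to B$ of simplicial sets a \emph{lax epimorphism} if $\Fun(B,\cat C)\to\Fun(A,\cat C)$ is fully faithful for every $\infty$-category $\cat C$. Such maps are closed under composition and under passage to opposites. Restricting a diagram along one does not change its cocones, and hence does not change its colimit.

We shall use the following criterion. A monotone map $f\colon A\to B$ of posets is a lax epimorphism if it has a monotone section $s$ such that $sf$ is joined to the identity by a zigzag of pointwise inequalities between monotone maps over $B$. Indeed, $f^*$ and $s^*$ are then inverse equivalences between $\Fun(B,\cat C)$ and the full subcategory of functors on $A$ that invert the arrows in the fibres of $f$.

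Let $U$ be the forgetful functor from simplicial to semisimplicial sets and $L$ its left adjoint. For a semisimplicial set $K$, let $\el(K)$ be its category of simplices, with arrows going from a simplex to its faces. There is a natural \emph{first vertex map} $\el(K)\to LK$. It sends a chain $x_0\to\dots\to x_k$ to the restriction of $x_0$ to the first vertices of $x_0,\dots,x_k$.

For a simplicial set $D$, let $K_D$ be the semisimplicial set whose $n$-simplices are the $n$-simplices of $D$ with vertices labelled by natural numbers $a_0>\dots>a_n$. Forgetting the labels gives a map $LK_D\to D$.

\begin{lemma}\label{lem:lax}
The maps $\el(K)\to LK$ and $LK_D\to D$ are lax epimorphisms.
\end{lemma}

\begin{proof}
As functors of $K$ and $D$, the sources and targets preserve colimits and monomorphisms. The functor $\Fun(-,\cat C)$ takes coproducts, pushouts along monomorphisms and unions of sequences to limits of $\infty$-categories, and a limit of fully faithful functors is fully faithful. By induction over skeleta, we may assume that $K$ and $D$ are representable, say by $[n]$.

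The first map then sends a non-empty subset $T\subseteq[n]$ to $\min T$, where subsets are ordered by reverse inclusion. It has the section $s(j)=\{j,\dots,n\}$, and $s(\min T)\le T$.

The second map is the projection $f$ to $[n]$ from the set $[n]\times\mathbb N$, ordered by declaring $(j,a)<(j',a')$ when $j\le j'$ and $a>a'$. The maps
\[
s(j)=(j,n-j),\qquad g(j,a)=(j,a+n-j+1)
\]
are monotone, $s$ is a section of $f$, and $\mathrm{id}\ge g\le sf$ over $[n]$. In both cases the criterion applies.
\end{proof}

Put $Q(D)=\el(K_D)$. An object is a pair $(S,\sigma)$, where $S\subseteq\mathbb N$ is finite and non-empty and $\sigma$ is a simplex of $D$ whose vertices are labelled by $S$ in decreasing order. Since a face is determined by its labels, $Q(D)$ is a poset, in which
\[
(S',\sigma')\le(S,\sigma)\quad\text{if and only if}\quad S'\supseteq S\text{ and }\sigma'|_S=\sigma .
\]
By Lemma~\ref{lem:lax}, we have a lax epimorphism $u\colon Q(D)\to D$. It sends $(S,\sigma)$ to the vertex labelled $\max S$.

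\begin{corollary}\label{cor:chains}
Every small simplicial set $D$ receives a lax epimorphism from a poset $P$ which consists of the non-empty finite chains in some small poset, ordered by inclusion.
\end{corollary}

\begin{proof}
Apply the first half of Lemma~\ref{lem:lax} to the semisimplicial set of strict chains in $Q(D)^\op$ and pass to opposites. This shows that $\max\colon P\to Q(D)$ is a lax epimorphism, where $P$ is the poset of chains in $Q(D)$. Now compose with $u$.
\end{proof}

\begin{proposition}\label{prop:poset}
Let $C$ be a small quasicategory and $Q=Q(C)$. The geometric morphism $\Psh(Q)\to\Psh(C)$ with inverse image $u^*$ is acyclic.
\end{proposition}

\begin{proof}
The functor $u^*$ is fully faithful and has a left adjoint $u_!$. By Corollary~\ref{cor:MW}, it suffices to verify~\eqref{eq:projection}. Both sides preserve colimits in $Z$, so we may assume that $Z$ is represented by some $x=(S,\sigma)$. Let $c=u(x)$. After pulling $B$ back, we may assume that $A$ is represented by $c$. The map~\eqref{eq:projection} is then the counit of $v_!\dashv v^*$, where $v\colon Q_{/x}\to C_{/c}$ is induced by $u$. So we must show that $v^*$ is fully faithful.

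Let $m=\max S$. Let $Q'\subseteq Q_{/x}$ consist of the pairs $(S',\sigma')$ such that all elements of $S'\setminus S$ exceed $m$, and let $R=Q'\setminus\{x\}$. Shifting labels by $m+1$ identifies $R$ with $Q(C_{/\sigma})$, and under this identification $v|_R$ is the composite
\[
Q(C_{/\sigma})\xrightarrow{\;u\;}C_{/\sigma}\longrightarrow C_{/c}.
\]
The second map is a trivial fibration, since $c$ is the first vertex of $\sigma$. Hence restriction along $v|_R$ is fully faithful.

Let $F,G\in\Psh(C_{/c})$. The inclusion $Q'\subseteq Q_{/x}$ has a left adjoint $\rho$, which deletes the labels in $S'\setminus S$ that are smaller than $m$. This does not change the largest label, so $v$ inverts each arrow $y\le\rho(y)$. Therefore $v^*F$ is the left Kan extension of its restriction to $Q'$.

Next, $Q'$ is $R$ with a greatest element $x$ adjoined, and $v(x)$ is terminal in $C_{/c}$. Thus
\[
G(v(x))\simeq\Map(1,G)\simeq\Map(1,v^*G|_R),
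\]
which says that $v^*G|_{Q'}$ is the right Kan extension of its restriction to $R$. It follows that the restriction maps
\[
\Map(v^*F,v^*G)\longrightarrow\Map(v^*F|_{Q'},v^*G|_{Q'})\longrightarrow\Map(v^*F|_R,v^*G|_R)
\]
are equivalences. Their composite with $\Map(F,G)\to\Map(v^*F,v^*G)$ is an equivalence as well, and so $v^*$ is fully faithful.
\end{proof}

\section{Adjoining a section}\label{sec:section}

This section constructs the elementary step of our small object argument. It adjoins a section of a given sheaf over a given open, and it has no effect outside that open (Proposition~\ref{prop:section}).

Fix an $\infty$-topos $\cat Y$, a subterminal object $V$, a small poset $P$ and a diagram $V_\bullet\colon P\to\cat Y$ of subobjects of $V$. Let $P_\bot$ be $P$ with a new least element $\bot$, and let $\cat T=\Fun(P_\bot,\cat Y)$. The projection $\pi\colon\cat T\to\cat Y$ has the constant diagram functor as inverse image and evaluation at $\bot$ as direct image. Define subterminal objects $\widetilde V$ and $W$ of $\cat T$ by
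\[
\widetilde V(\bot)=W(\bot)=\varnothing,\qquad \widetilde V(a)=V_a,\qquad W(a)=1\qquad(a\in P).
\]
Let $\cat S$ be the subtopos of $\cat T$ obtained by inverting the inclusion $\widetilde V\to\pi^*V\cup W$, and let $s\colon\cat S\to\cat Y$ be the restriction of $\pi$. Informally, the fibre of $s$ over a point of $V$ is the poset of those $a$ for which $V_a$ contains the point, and all other fibres are singletons.

By \ref{T:sub} and \ref{T:product}, this construction commutes with base change: the base change of $s$ along $q\colon\cat Y'\to\cat Y$ is the morphism constructed from $q^*V$ and $q^*V_\bullet$.

\begin{lemma}\label{lem:parts}
Let $i\colon\cat K\to\cat Y$ be the closed complement of $V$.
\begin{enumerate}
\item The base change of $s$ to $\cat Y_{/V}$ is the morphism $t\colon\Fun(P,\cat Y)_{/V_\bullet}\to\cat Y_{/V}$ with inverse image $t^*F=V_\bullet\times F$. This functor has the left adjoint $t_!=\colim_P$.
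\item The closed complement of $s^*V$ is a morphism $i'\colon\cat K\to\cat S$ with $si'\simeq i$. We have $i'^*\simeq i^*s_*$, and $i^*$ inverts the unit of $s^*\dashv s_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\widetilde V$ is contained in both $\pi^*V$ and $W$, these three objects become equal to their union in $\cat S$. By \ref{T:sub}, the open subtopos of $\cat S$ determined by $s^*V$ is therefore $\cat T_{/\widetilde V}\simeq\Fun(P,\cat Y)_{/V_\bullet}$. This gives (i).

Similarly, the closed complement of $s^*V$ is the closed complement of $\pi^*V\cup W$ in $\cat T$. The closed complement of $W$ is the section $e\colon\cat Y\to\cat T$ of $\pi$ for which $e^*$ is evaluation at $\bot$, so that $e^*=\pi_*$. Hence the closed complement of $\pi^*V\cup W$ is $ei\colon\cat K\to\cat T$, and $i'$ is its factorisation through $\cat S$.

Regard $\cat S$ as a full subcategory of $\cat T$, with reflection $\ell$. Then $i'^*\ell\simeq i^*e^*=i^*\pi_*$, and restricting to $\cat S$ gives $i'^*\simeq i^*s_*$. Finally, the unit $F\to s_*s^*F$ is obtained by applying $\pi_*$ to the map $\pi^*F\to\ell\pi^*F$. This map is inverted by $\ell$, and hence by $i^*\pi_*$.
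\end{proof}

\begin{lemma}\label{lem:step}
If $\colim_PV_\bullet\to V$ is invertible, then $s$ is acyclic.
\end{lemma}

\begin{proof}
The hypothesis is stable under base change, so it suffices to check the two conditions of Definition~\ref{def:acyclic} for $s$ itself. By \ref{T:open}, we can do so separately on the open and the closed part.

Colimits in $\cat Y$ are universal, so the counit $t_!t^*F\simeq(\colim_PV_\bullet)\times F\to F$ is invertible. Thus $t^*$ is fully faithful, and the unit of $s^*\dashv s_*$ is invertible over $V$. It is invertible on $\cat K$ by Lemma~\ref{lem:parts}(ii). Hence $s^*$ is fully faithful, and the same holds for all base changes of $s$.

Let $\beta$ be the Beck--Chevalley map of $s$ along some $q\colon\cat Y'\to\cat Y$. Over $s^*V$ it restricts to the Beck--Chevalley map of $t$. This is invertible, since its mate $t'_!q'^*\to q^*t_!$ expresses that $q^*$ preserves $P$-indexed colimits. On the closed part, $i'^*\beta\simeq i^*s_*\beta$ is invertible by~\eqref{eq:push}.
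\end{proof}

\begin{proposition}\label{prop:section}
Let $Y$ be a locale, $V$ an open of $Y$, and $B\to V$ a map in $\Sh(Y)$. There is a map of locales $s\colon Y_B\to Y$ such that:
\begin{enumerate}
\item $s^*B\to s^*V$ has a section;
\item if a geometric morphism $q\colon\cat X\to\Sh(Y)$ inverts $B\to V$, then the base change of $s$ along $q$ is acyclic.
\end{enumerate}
\end{proposition}

\begin{proof}
The sheaf $B$ is a small colimit of opens contained in $V$. By Corollary~\ref{cor:chains}, we can write $B\simeq\colim_PV_\bullet$, where $P$ is a poset of non-empty finite chains. Let $s\colon\cat S\to\Sh(Y)$ be the morphism constructed above. In $P_\bot$, two chains with a common upper bound have their union as a join. So $\cat S$ is localic by parts (iii) and (i) of Lemma~\ref{lem:localic}, and we define $Y_B$ by $\cat S\simeq\Sh(Y_B)$.

The colimit cocone defines a map $V_\bullet\to V_\bullet\times B=t^*B$ over $V_\bullet$, which proves (i). Since $q^*B\simeq\colim_Pq^*V_\bullet$, part (ii) follows from Lemma~\ref{lem:step}.
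\end{proof}

\section{A small object argument for subtoposes}\label{sec:soa}

We now iterate Proposition~\ref{prop:section} in order to impose a left exact localisation. Together with Proposition~\ref{prop:poset}, this gives the localic cover.

\begin{proposition}\label{prop:soa}
Let $Y$ be a locale and $\cat X$ a subtopos of $\Sh(Y)$. There is a map of locales $f\colon Y'\to Y$ such that $\Sh(Y')\to\Sh(Y)$ factors through an acyclic morphism $\Sh(Y')\to\cat X$.
\end{proposition}

\begin{proof}
Write $\cat X=\Sh(Y)[\Sigma^{-1}]$. Every sheaf is a colimit of opens and colimits are universal, so we may replace $\Sigma$ by the set of pullbacks of its members along maps out of opens. Thus we assume that $\Sigma$ is a small family of maps $A_\alpha\to V_\alpha$, with each $V_\alpha$ an open of $Y$.

We construct a tower of locales $f_k\colon Y_k\to Y$, starting from $Y_0=Y$. Given $Y_k$, an index $\alpha$ and an open $V\le V_\alpha$ of $Y$, put
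\[
\Gamma_k(\alpha,V)=\Map_{\Sh(Y_k)}(f_k^*V,f_k^*A_\alpha).
\]
A \emph{lifting problem at stage $k$} consists of such $\alpha$ and $V$, an integer $n\ge0$, and a map $x\colon S^{n-1}\to\Gamma_k(\alpha,V)$, where $S^{-1}=\varnothing$. We choose one $x$ in each homotopy class, so that the lifting problems form a small set. For each of them, let $A=f_k^*(A_\alpha\times V)$ and define the \emph{sheaf of solutions} $B_x$ by the pullback
\[
\begin{tikzcd}
B_x \ar[r] \ar[d] & A \ar[d]\\
f_k^*V \ar[r,"x"'] & A^{S^{n-1}}
\end{tikzcd}
\]
in $\Sh(Y_k)_{/f_k^*V}$, where the right-hand map is the diagonal. A section of $B_x\to f_k^*V$ is a null-homotopy of $x$. As the square involves only finite limits, it is preserved by inverse images.

Let $Y_{k+1}$ be the fibre product over $Y_k$ of the locales $(Y_k)_{B_x}$ of Proposition~\ref{prop:section}, for all lifting problems $x$ at stage $k$. Let $Y'=\lim_kY_k$, with projection $f\colon Y'\to Y$. We establish two properties of $Y'$.

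First, \emph{the base change of $f$ to $\cat X$ is acyclic}. Put $\cat X_k=\cat X\times_{\Sh(Y)}\Sh(Y_k)$. The morphism $\cat X_k\to\Sh(Y_k)$ inverts each map $A\to f_k^*V$ as above, and hence each $B_x\to f_k^*V$. By Proposition~\ref{prop:section}(ii) and \ref{T:localic}, $\cat X_{k+1}\to\cat X_k$ is a fibre product of acyclic morphisms. By Lemma~\ref{lem:closure}, the morphism
\[
\cat X\times_{\Sh(Y)}\Sh(Y')\simeq\lim_k\cat X_k\longrightarrow\cat X
\]
is acyclic.

Secondly, \emph{$f$ inverts $\Sigma$}. Fix $\alpha$. By Proposition~\ref{prop:section}(i), every map from a sphere to $\Gamma_k(\alpha,V)$ becomes null-homotopic in $\Gamma_{k+1}(\alpha,V)$. Since spheres are compact, $\col\!\!\operatorname*{}$%
\makeatletter\makeatother
the space $\colim_k\Gamma_k(\alpha,V)$ is contractible for every $V\le V_\alpha$. Now consider the sheaf
\[
\overline A=\colim_k\,(V_\alpha\times f_{k*}f_k^*A_\alpha).
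\]
It is the sheafification of the presheaf whose value at $V$ is $\colim_k\Gamma_k(\alpha,V)$ if $V\le V_\alpha$, and is empty otherwise. Hence $\overline A\simeq V_\alpha$. The unit $A_\alpha\to f_*f^*A_\alpha$ factors through $\overline A$, so by adjunction the identity of $f^*A_\alpha$ factors through $f^*V_\alpha$. Thus $f^*A_\alpha$ is a retract of a subterminal object and is itself subterminal. As there are maps in both directions, $f^*A_\alpha\to f^*V_\alpha$ is invertible.

By the second property, $\Sh(Y')\to\Sh(Y)$ factors through $\cat X$. Since $\cat X\to\Sh(Y)$ is a monomorphism, $\cat X\times_{\Sh(Y)}\Sh(Y')\simeq\Sh(Y')$, and the first property completes the proof.
\end{proof}

\begin{theorem}[Localic covers]\label{thm:cover}
For every $\infty$-topos $\cat X$, there are a locale $Y$ and an acyclic morphism $\Sh(Y)\to\cat X$. In particular, $\cat X$ is equivalent to a full subcategory of $\Sh(Y)$ closed under small limits and colimits.
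\end{theorem}

\begin{proof}
Present $\cat X$ as a subtopos of $\Psh(C)$ for a small quasicategory $C$, and put
\[
\cat X'=\cat X\times_{\Psh(C)}\Psh(Q(C)).
\]
The projection $\cat X'\to\cat X$ is acyclic by Proposition~\ref{prop:poset}. Moreover, $\cat X'$ is a subtopos of $\Psh(Q(C))$ by \ref{T:sub}, and hence of a localic $\infty$-topos by Lemma~\ref{lem:localic}(ii). Proposition~\ref{prop:soa} gives an acyclic morphism $\Sh(Y)\to\cat X'$, and we take the composite. The last assertion follows from Lemma~\ref{lem:open}.
\end{proof}

\section{Hypercovers and descent}\label{sec:descent}

The fibre product of a localic cover with itself need not be localic, so we cover it again and continue. This section shows that the resulting hypercover presents the given $\infty$-topos.

Fix an $\infty$-topos $\cat X$. For a simplicial object $X$ of $\Top_{/\cat X}$ and a simplicial set $K$, let $X(K)$ be the limit in $\Top_{/\cat X}$ of the objects $X_n$ over the category of simplices of $K$. This is the restriction of a functor that takes colimits in $\Psh(\Delta)$ to limits. In particular $X(\varnothing)=\cat X$. If the category of simplices is weakly contractible, then $X(K)$ is also the limit in $\Top$. We use the same notation for semisimplicial objects and sets.

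\begin{definition}
A simplicial or semisimplicial object $X$ of $\Top_{/\cat X}$ is a \emph{hypercover} if $X_n\to X(\partial\Delta[n])$ is acyclic for all $n\ge0$. It is \emph{localic} if every $X_n$ is localic.
\end{definition}

\begin{lemma}\label{lem:mono}
If $X$ is a hypercover and $K\to K'$ is a monomorphism, then $X(K')\to X(K)$ is acyclic.
\end{lemma}

\begin{proof}
The relative skeleta of $K'$ present this morphism as the limit of a tower. Each step is a fibre product of base changes of $X_n\to X(\partial\Delta[n])$, so Lemma~\ref{lem:closure} applies.
\end{proof}

\begin{proposition}[Descent]\label{prop:descent}
If $X$ is a simplicial hypercover of $\cat X$, then inverse image induces an equivalence $\cat X\to\lim_{[n]\in\Delta}X_n$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:mono}, each inverse image $\cat X\to X_n$ is fully faithful. Since $\Delta$ is weakly contractible, the functor in the statement is fully faithful, and its essential image consists of the compatible families $(G_n)$ in which every $G_n$ comes from $\cat X$. Each $G_n$ is an inverse image of $G_0$. It therefore suffices to show that $G_0$ comes from $\cat X$, for any compatible family.

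Let $p\colon X_0\to\cat X$ be the augmentation, and let $p_1,p_2\colon X_0\times_{\cat X}X_0\to X_0$ be the projections. The objects $p_1^*G_0$ and $p_2^*G_0$ have equivalent inverse images in $X_1$. As $X_1\to X_0\times_{\cat X}X_0$ is acyclic, they are themselves equivalent. Since $p$ is acyclic, $p_1^*$ is fully faithful and the Beck--Chevalley map is invertible, whence
\[
G_0\simeq p_{1*}p_1^*G_0\simeq p_{1*}p_2^*G_0\simeq p^*p_*G_0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:hypercover}
Every $\infty$-topos $\cat X$ has a localic simplicial hypercover.
\end{proposition}

\begin{proof}
We first construct a semisimplicial one, by induction on dimension. To extend a semisimplicial object $X$ from dimensions below $n$ to dimension $n$ is to choose an object over $X(\partial\Delta[n])$. By Theorem~\ref{thm:cover}, we can choose a localic $X_n$ with an acyclic morphism to $X(\partial\Delta[n])$.

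Now put $\widehat X_n=X(U\Delta[n])$, which defines a simplicial object of $\Top_{/\cat X}$. Restriction of presheaves preserves colimits, so $\widehat X(K)\simeq X(UK)$ for every simplicial set $K$. Since $U$ preserves monomorphisms, $\widehat X$ is a hypercover by Lemma~\ref{lem:mono}. The category of simplices of $U\Delta[n]$ is weakly contractible, by~\cite[Lemma~6.5.3.7]{HTT} and the cofinality criterion~\cite[Theorem~4.1.3.1]{HTT}. Hence $\widehat X_n$ is a limit in $\Top$ of localic $\infty$-toposes, and is localic by \ref{T:localic}.
\end{proof}

We can now prove our first representation theorem. Its form of the Kan condition, in which horn maps are required to be covers, is the one familiar from Lie $\infty$-groupoids~\cite{Hen}.

\begin{theorem}[Joyal--Tierney theorem for $\infty$-toposes]\label{thm:open}
For every $\infty$-topos $\cat X$, there is a simplicial locale $Y_\bullet$ such that:
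\begin{enumerate}
\item $\cat X\simeq\Sh(Y_\bullet)$;
\item all face maps and horn maps of $Y_\bullet$ are open surjections, and in fact are acyclic.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ be a localic simplicial hypercover of $\cat X$. Since $\Sh\colon\Loc\to\Top$ is fully faithful, its underlying simplicial object is $[n]\mapsto\Sh(Y_n)$ for a simplicial locale $Y_\bullet$. Part (i) is Proposition~\ref{prop:descent}.

Horns are weakly contractible and $\Sh$ preserves limits, so $X(\Lambda^k[n])\simeq\Sh(Y(\Lambda^k[n]))$. Thus both face maps and horn maps are induced by monomorphisms of simplicial sets, and (ii) follows from Lemmas~\ref{lem:mono} and~\ref{lem:open}.
\end{proof}

\begin{corollary}\label{cor:relation}
Every subtopos $\cat X$ of a localic $\infty$-topos is equivalent to the equivariant sheaves on the nerve of an equivalence relation in $\Loc$ whose projections are open surjections.
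\end{corollary}

\begin{proof}
Let $Y'\to Y$ be as in Proposition~\ref{prop:soa}. The \v Cech nerve of $\Sh(Y')\to\cat X$ is a hypercover, since its matching morphisms in positive dimensions are invertible. As $\cat X\to\Sh(Y)$ is a monomorphism, it is given by the nerve of the equivalence relation $Y'\times_YY'$. Apply Proposition~\ref{prop:descent} and Lemmas~\ref{lem:mono} and~\ref{lem:open}.
\end{proof}

\section{Kan complexes in locales}\label{sec:effective}

In Theorem~\ref{thm:open}, horns can be filled only after passing to a cover. We conclude by using the effective model structure to obtain fillers that are defined globally, as composition and inversion are in a localic groupoid.

The category $\Loc$ has finite limits, and its coproducts are disjoint and stable under pullback, since they are decompositions into disjoint opens. It is therefore countably lextensive, and the category $\sLoc$ of simplicial locales carries the effective model structure~\cite[Theorem~9.9]{GHSS}. We recall three of its features.
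\begin{itemize}[itemsep=0pt]
\item The fibrant objects, called \emph{Kan complexes}, are those whose horn maps are split epimorphisms~\cite[Definition~1.3]{GHSS}.
\item A map $Y_\bullet\to Z_\bullet$ is a trivial fibration if and only if $\Hom(E,Y_\bullet)\to\Hom(E,Z_\bullet)$ is a trivial Kan fibration for every locale $E$~\cite[Proposition~1.4]{GHSS}.
\item Every trivial cofibration is a retract of a sequential composite of pushouts of countable coproducts of maps $\Lambda^k[n]\cdot E\to\Delta[n]\cdot E$, where $E$ is a locale and the dot denotes the levelwise copower. All these maps are levelwise coproduct inclusions, and the colimits are computed levelwise~\cite[Proposition~3.17 and Theorem~4.2]{GHSS}.
\end{itemize}
By \ref{T:limits}, formula~\eqref{eq:equivariant} defines a functor $\sLoc\to\Top$, which sends $Y_\bullet$ to the colimit of $[n]\mapsto\Sh(Y_n)$.

\begin{proposition}\label{prop:invariance}
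The functor $\Sh\colon\sLoc\to\Top$ inverts the weak equivalences of the effective model structure.
\end{proposition}

\begin{proof}
It suffices to treat trivial fibrations and trivial cofibrations. For an $\infty$-topos $\cat W$, the Yoneda lemma identifies $\Map(\Sh(Y_\bullet),\cat W)$ with the space of natural transformations from $E\mapsto|\Hom(E,Y_\bullet)|$ to $E\mapsto\Map(\Sh(E),\cat W)$, as presheaves on $\Loc$. A trivial fibration induces an equivalence on the first of these presheaves, and so it is inverted.

The functor $\Sh\colon\Loc\to\Top$ preserves coproducts. As in~\cite[Lemma~2.9]{GHSS}, it follows that it preserves pushouts along coproduct inclusions and colimits of sequences of such inclusions. Indeed, the former are coproducts of squares with two parallel identities, and the latter are coproducts of eventually constant sequences. Hence $\Sh\colon\sLoc\to\Top$ preserves all the colimits occurring in the above description of trivial cofibrations.

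Finally, $\Sh(K\cdot E)$ is the colimit in $\Top$ of the constant diagram $\Sh(E)$ over the homotopy type of $K$. It is therefore unchanged by a horn inclusion. Equivalences are closed under colimits, sequential composition and retracts, so every trivial cofibration is inverted.
\end{proof}

\begin{theorem}\label{thm:effective}
Every $\infty$-topos is equivalent to the $\infty$-category of equivariant sheaves on a Kan complex in $\Loc$. Thus equivariant sheaves define an essentially surjective functor
\[
\operatorname{Ho}_\infty(\sLoc)\longrightarrow\Top
\]
on the $\infty$-category associated to the effective model structure.
\end{theorem}

\begin{proof}
The functor exists by Proposition~\ref{prop:invariance}. Given an $\infty$-topos $\cat X$, let $Y_\bullet$ be as in Theorem~\ref{thm:open}, and let $Y_\bullet\to Z_\bullet$ be a fibrant replacement. Then $Z_\bullet$ is a Kan complex and $\Sh(Z_\bullet)\simeq\Sh(Y_\bullet)\simeq\cat X$.
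\end{proof}

\begin{remark}
The nerve of an open localic groupoid has horn maps that are both open and split. Theorems~\ref{thm:open} and~\ref{thm:effective} obtain these two properties for an arbitrary $\infty$-topos, by two weakly equivalent simplicial locales. We do not claim that one simplicial locale can always have both. By Corollary~\ref{cor:relation}, it can for subtoposes of localic $\infty$-toposes.
\end{remark}

\end{document}
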